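\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\bp}{\mathbf p}
\newcommand{\bm}{\mathbf m}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propo}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\title[H\"older continuity for anisotropic equations]{H\"older continuity for anisotropic parabolic equations with measurable coefficients: the sharp condition on the exponents $p_i$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider bounded non-negative solutions to equations with measurable coefficients modelled on
\[
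u_t-\sum_{i=1}^N D_i\big(|D_iu^{m_i}|^{p_i-2}D_iu^{m_i}\big)=0,\qquad m_i>0,\quad p_i>1 .
\]
Let $p_-=\min p_i$ and $S=1/p_-+\sum_{p_i>p_-}1/p_i$. Suppose that the $p_i$ are all equal, or that $p_-\ge2$ and $S\le1$. We prove local H\"older continuity under conditions on the $m_i$ that allow arbitrarily large gaps between the exponents, and the result is stable under small changes of all the exponents. For every other choice of the $p_i$, and for all $m_i$, we construct a bounded discontinuous solution. In particular, the condition on the $p_i$ is necessary and sufficient for the anisotropic $p$-Laplacian with measurable coefficients. For stationary solutions the necessary and sufficient condition is $S\le 1$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Main Results}

\noindent The subject of this paper is the interior continuity of bounded solutions to equations such as
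\begin{equation}\label{model}
u_t-\sum_{i=1}^N D_i\Big(c_i(x,t)\,|D_iu^{m_i}|^{p_i-2}D_iu^{m_i}\Big)=0,\qquad u\ge0,
\end{equation}
where the $c_i$ are measurable and lie between two positive constants. In the isotropic case the theory was founded by DiBenedetto and his collaborators \cite{DiB}, and it was carried over to doubly nonlinear equations by Ivanov \cite{Iva} and by Porzio and Vespri \cite{PV}, among others. The exact isotropic range of H\"older continuity has just been found by Cassanello, Henriques, Sch\"atzler and Liao \cite{CHSL}.

\noindent Much less is known for anisotropic equations, even stationary ones. Solutions can be unbounded \cite{Gia}. Bounded stationary solutions are Lipschitz continuous if $c_i=m_i=1$ and $p_i\ge2$ \cite{BB}. For rough coefficients there are results when the $p_i$ take two values \cite{LS,DMV,PRV,LSV}, when their harmonic mean equals $N$ \cite{CHS}, and when they are close to each other \cite{DGV16}. For the anisotropic porous medium equation see \cite{Hen}. The continuity of bounded solutions to the parabolic anisotropic $p$-Laplacian is recorded as unknown in \cite{CGS}. The work closest to ours is that of Ciani, Henriques, Savchenko and Skrypnik \cite{III}, which builds on \cite{I,II} and proves H\"older continuity under smallness assumptions on the anisotropy. Our aim is to find out which of these assumptions can be removed and which cannot.

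\noindent Let $N\ge2$, let $\Omega\subset\R^N$ be open and let $\Omega_T=\Omega\times(0,T]$. As in \cite{III}, we consider
\begin{equation}\label{eq}
u_t-\sum_{i=1}^ND_ia_i(x,t,u,Du)=0\quad\text{in }\Omega_T,
\end{equation}
where the $a_i$ are Carath\'eodory functions. With $m_-=\min m_i$ and $\mathcal E=\sum_i u^{(m_i-m_-)(p_i-1)}|D_iu^{m_-}|^{p_i}$, we assume
\begin{equation}\label{str}
\sum_{i=1}^Na_i\,D_iu^{m_-}\ge C_0\,\mathcal E,\qquad |a_i|\le C_1\,u^{\frac{(m_i-m_-)(p_i-1)}{p_i}}\,\mathcal E^{\frac{p_i-1}{p_i}},\qquad C_0,C_1>0 .
\end{equation}
Equation \eqref{model} is of this form.

\medskip\noindent{\bf Exponents.} Let $\bp=(p_i)$, $\bm=(m_i)$ and $\boldsymbol\lambda=(\lambda_i)$, where $p_i>1$, $m_i>0$ and $\lambda_i=m_i(p_i-1)$. The subscripts $-$ and $+$ denote the smallest and the largest entry. We put
\[
\frac1{\bar p}=\frac1N\sum_{i}\frac1{p_i},\qquad \varkappa=\bar p-N+\bar p\sum_i\frac{\lambda_i}{p_i},\qquad \bar\varkappa=\bar p+N(\bar p-2).
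\]
These are the quantities of \cite{III}, but we do not assume $\bar p<N$. We shall also use
\[
I(\bp)=\{i:p_i=p_-\},\qquad S(\bp)=\frac1{p_-}+\sum_{i\notin I(\bp)}\frac1{p_i},
\]
and $I(\cdot)$ has the same meaning for other vectors. In $S$ the smallest exponent is counted only once, whatever its multiplicity. We call $\bp$ \emph{admissible} if
\begin{equation}\label{adm}
p_-=p_+,\qquad\text{or}\qquad p_-\ge2\ \text{ and }\ S(\bp)\le1 .
\end{equation}
In both cases $S(\bp)\le1$. We call the pair $(\bp,\bm)$ \emph{compatible} if $\bp$ is admissible and one of the following holds:
\begin{itemize}
\item[(a)] $p_-=p_+\le2$ and $\bar\varkappa\ge0$;
\item[(b)] $p_-=p_+\ge2$ and $\lambda_->1$;
\item[(c)] $\lambda_-=\lambda_+$, $\varkappa\ge0$ and $\bar\varkappa\ge0$;
\item[(d)] $p_-=p_+\le2$ and $\lambda_-=\lambda_+\le1$;
\item[(e)] $p_-\ge2$, $\lambda_-\ge1$ and $I(\boldsymbol\lambda)=I(\bp)$.
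\end{itemize}

\medskip\noindent{\bf Local weak solution.} By a \emph{solution} we mean a non-negative, locally bounded function $u$, continuous in time with values in $L^1_{loc}(\Omega)$, such that $D_iu^{m_-}\in L^{p_i}_{loc}(\Omega_T)$ for all $i$ and \eqref{eq} holds in the sense of distributions. The locally bounded local weak solutions of \cite{III} are solutions in this sense. Suprema, infima and oscillations are essential ones.

\medskip\noindent{\bf Main Results.}

\begin{theorem}\label{T1}
Let $(\bp^0,\bm^0)$ be compatible. There exist $\epsilon_*,\alpha_*\in(0,1)$, depending only on $N,\bp^0,\bm^0,C_0,C_1$, such that if
\begin{equation}\label{near}
|\bp-\bp^0|+|\bm-\bm^0|\le\epsilon_*,
\end{equation}
then every solution to \eqref{eq}--\eqref{str} is locally H\"older continuous in $\Omega_T$ with exponent $\alpha_*$.
\end{theorem}

\begin{theorem}\label{T2}
Suppose that $\bp$ is not admissible, and let $\bm$ be arbitrary. There exist measurable coefficients $c_i$, lying between two positive constants, and a solution $u$ to \eqref{model} in $(-1,1)^{N+1}$, such that $1\le u\le5$ and the oscillation of $u$ is at least $1$ in every neighbourhood of the origin. If $S(\bp)>1$, then $u$ and the $c_i$ can be taken independent of $t$.
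\end{theorem}

\noindent The two theorems of \cite{III} assume that $\lambda_+-\lambda_-$ is small. The first also assumes $\lambda_+<1$ and $\varkappa>0$. The second assumes $\lambda_+>1$, $\bar\varkappa>0$ and that $p_+-p_-$ is small. For nearly equal exponents, both follow from cases (c) and (d) of Theorem \ref{T1}, which also cover the borderline values $\lambda_+=1$, $\varkappa=0$ and $\bar\varkappa=0$. The main gains are the following.
\begin{itemize}
\item Cases (a) and (b) remove the smallness of $\lambda_+-\lambda_-$. In (a) the $m_i$ are arbitrary. For instance, solutions to the anisotropic porous medium equation with measurable coefficients are H\"older continuous for all $m_i>0$, even if fast and slow directions are both present.
\item Case (c) replaces the smallness of $p_+-p_-$ by \eqref{adm}, which is necessary by Theorem \ref{T2}.
\item In case (e) both gaps can be large. An example is $m_i=1$ and $2\le p_1=\dots=p_{N-1}<p_N$, with no upper bound on $p_N$.
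\end{itemize}
For non-negative solutions of isotropic equations, Theorem \ref{T1} gives the whole range of \cite{CHSL}. By \cite[Theorem 1.2]{CHSL}, the conditions on $\varkappa$ and $\bar\varkappa$ cannot be dropped from (a) and (c). We do not claim that, for an admissible $\bp$, the list (a)--(e) exhausts the $\bm$ for which continuity holds.

\medskip\noindent{\bf The anisotropic $\bp$-Laplacian.} If all $m_i=1$, then \eqref{str} is unaffected by adding a constant to $u$, so the sign of $u$ is irrelevant. In this case the answer is complete.

\begin{corollary}\label{C}
Let $m_1=\dots=m_N=1$.
\begin{itemize}
\item[(i)] All locally bounded solutions of all equations \eqref{eq}--\eqref{str} are continuous if and only if $\bp$ is admissible.
\item[(ii)] All locally bounded, time-independent solutions of all such equations are continuous if and only if $S(\bp)\le1$.
\end{itemize}
When these conditions hold, the solutions are locally H\"older continuous.
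\end{corollary}

\noindent Part (ii) contains De Giorgi's theorem, where $S=1/p_-$, and the whole range $\bar p\ge N$. If $S>1$, the example is a bounded discontinuous local minimizer of the convex functional $\sum_i\frac1{p_i}\int c_i(x)|D_iu|^{p_i}dx$. Since non-admissible vectors come arbitrarily close to isotropic ones, the number $\epsilon_*$ in Theorem \ref{T1} must in general depend on $C_0$ and $C_1$.

\begin{remark}\rm
Theorem \ref{T2} bears on two statements in the literature.

First, \cite[Theorem 1.1]{III} is stated without a hypothesis on $p_+-p_-$, and one is needed. Indeed, for $N=2$, $\bp=(\frac32,\frac74)$ and $\bm=(1,\frac23)$ we have $\lambda_1=\lambda_2=\frac12$, $\bar p<2$ and $\varkappa=\frac8{13}$, while $S=\frac{26}{21}>1$.

Second, \cite{LS,DMV} are quoted in \cite{BK} (see also \cite{DGV16}) as giving H\"older continuity for rough coefficients when $p_1<p_2=\dots=p_N$. If $\frac1{p_1}+\frac{N-1}{p_2}>1$, no such statement can hold for all equations \eqref{model}. We have not checked whether the precise hypotheses of those papers exclude our examples. Remark \ref{explicit} gives an example for \eqref{eq}--\eqref{str} in closed form.
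\end{remark}

\noindent The main new step in the proof of Theorem \ref{T1} is to shrink the level sets of the \emph{trace} of the solution on the subspace spanned by the directions of smallest exponent. At low levels the intrinsic cubes collapse onto this subspace, and the condition $S\le1$ prevents the trace from having jumps. The proof of a De Giorgi lemma for traces by compactness is modelled on Caffarelli and Vasseur \cite{CV}. The two-stage iteration, first near $u=0$ and then away from it, is the one used in \cite{III}. The decreasing levels in Lemma \ref{sing} are a discrete form of the exponential change of variables of \cite{DGV12}. Lemma \ref{DG} is in the spirit of \cite{Liao}, and the logarithmic cutoff in Lemma \ref{mass} is taken from \cite{CHSL}.

\noindent For Theorem \ref{T2} we prescribe the level surfaces of $u$ and solve for the flux. Self-similar discontinuous solutions of a different kind, caused by the degeneracy at $u=0$, appear in \cite{CHSL}. We then make the equation diagonal by convex integration, following the scheme of \cite{MS,AFS}.

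\section{Auxiliary Results}

\subsection{Setting and energy estimates}
In Sections 2--4 we fix $(\bp^0,\bm^0)$ with $S(\bp^0)\le1$. The \emph{data} are $N,\bp^0,\bm^0,C_0,C_1$. The letter $\gamma$ denotes constants depending on the data, which are uniform for $(\bp,\bm)$ in a fixed small neighbourhood of $(\bp^0,\bm^0)$. Put
\[
K_r=\{x:|x_i|^{p_i}<r\ \text{for all } i\},\qquad Q_r=K_r\times(-r,0].
\]
The Euclidean dilate of a box $K$ by a factor $a$ is written $aK$.

Let $U$ be a solution in $Q_R$ with $0\le U\le1$. The constants in each statement below depend only on the data and on the parameters named in that statement. \emph{Each statement is asserted for $R$ large enough, and for $\epsilon_*$ in \eqref{near} small enough, in terms of the same quantities.} The constants do not depend on these last two choices.

We treat together the two \emph{sides} of $U$, namely
\[
v=U,\quad n_i=m_i,\quad \mu_i=m_i^0(p_i^0-1),\qquad\text{and}\qquad v=1-U,\quad n_i=1,\quad\mu_i=p_i^0-1 .
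\]
For either side, let $n=\min n_i$, $\mu=\min\mu_i$ and $I=\{i:\mu_i=\mu\}$. We call the side \emph{isotropic} if $I=\{1,\dots,N\}$. We say that it has the \emph{trace property} if it is isotropic or $I=I(\bp^0)$. Its intrinsic cubes are
\[
K(k,r)=\{x:|x_i|^{p_i}<r\,k^{\mu_i-\mu}\ \text{for all }i\}\subset K_r,\qquad 0<k\le1 .
\]

Each side satisfies $v_t=\dv b$, with $b=\pm(a_i)$. On $\{v<\frac12\}$ the field $b$ obeys \eqref{str} with $v,n_i$ in place of $u,m_i$, and with constants depending on the data. For $v=1-U$ this holds because $\frac12<U\le1$ on that set. Let $\mathcal E_v=\sum_iv^{(n_i-n)(p_i-1)}|D_iv^n|^{p_i}$.

Let $\phi\ge0$ be a non-increasing Lipschitz function that vanishes on $[2^{-n},\infty)$, with $\phi'<0$ where $\phi>0$. Let $H'(s)=\phi(s^n)$. Let $0\le\zeta\le1$ be Lipschitz and compactly supported in $x$, and let $q\ge p_+$. We test the equation with $\phi(v^n)\zeta^q$, which is justified by the usual mollification in time \cite{AL}. Young's inequality gives
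\begin{multline}\label{basic}
\int H(v)\zeta^q\,dx\Big|_{t_1}^{t_2}\ge\iint H(v)(\zeta^q)_t+\frac1\gamma\iint|\phi'(v^n)|\,\mathcal E_v\,\zeta^q\\
-\gamma\sum_i\iint_{\{\phi(v^n)>0\}}v^{(n_i-n)(p_i-1)}\frac{\phi(v^n)^{p_i}}{|\phi'(v^n)|^{p_i-1}}|D_i\zeta|^{p_i}\zeta^{q-p_i},
\end{multline}
where $\gamma$ also depends on $q$, and the double integrals are taken over $t_1<t<t_2$.

For $0<k\le\frac12$ define
\[
v_k=\min\{1,\max\{\tfrac14,v/k\}\},\qquad \Phi(s)=\int_s^\infty(1-\sigma^n)_+\,d\sigma .
\]
The function $\Phi$ is non-increasing and $1$-Lipschitz, and $\gamma^{-1}(1-s)_+^2\le\Phi(s)\le(1-s)_+$. Take $q=p_+$, $\phi(s)=(k^n-s)_+$ and $H(v)=-k^{n+1}\Phi(v/k)$ in \eqref{basic}, and divide by $k^{n+1}$. The result is
\begin{equation}\label{E}
\int\Phi(v/k)\zeta^{p_+}dx\Big|_{t_1}^{t_2}+\frac1\gamma\sum_ik^{\mu_i-1}\iint|D_iv_k|^{p_i}\zeta^{p_+}\le\gamma\iint_{\{v<k\}}\Big(|\zeta_t|+\sum_ik^{\mu_i-1}|D_i\zeta|^{p_i}\Big).
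\end{equation}
Here we have replaced $k^{n_i(p_i-1)}$ by $k^{\mu_i}$. This costs at most a factor $2$ if $k\ge k_*$ and $\epsilon_*$ is small in terms of $k_*$. In every argument below the levels have a positive lower bound $k_*$ that does not depend on $\epsilon_*$.

Now let $\zeta=\zeta(x)$ be a standard cutoff, equal to $1$ on $K(k,1)$ and supported in $2K(k,1)$. Set
\[
e(k,t)=\sum_ik^{\mu_i-\mu}\fint_{K(k,1)}|D_iv_k(x,t)|^{p_i}dx,\qquad W(k,t)=\frac1{|K(k,1)|}\int\Phi(v(x,t)/k)\,\zeta^{p_+}dx .
\]
Then $0\le W\le2^N$, and \eqref{E} gives, with $\gamma_0$ depending on the data,
\begin{equation}\label{G}
W(k,t_2)-W(k,t_1)+\frac{k^{\mu-1}}{\gamma_0}\int_{t_1}^{t_2}e(k,t)\,dt\le\gamma_0k^{\mu-1}(t_2-t_1).
\end{equation}
In particular,
\begin{equation}\label{G2}
\fint_{t_1}^{t_2}e(k,t)\,dt\le\gamma_0^2+2^N\gamma_0\,\frac{k^{1-\mu}}{t_2-t_1}.
\end{equation}
For an isotropic side the cutoff does not depend on $k$, so $W$ is non-decreasing in $k$.

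\subsection{A De Giorgi type lemma}
We use two classical facts. First, if $A_{j+1}\le CB^jA_j^{1+1/N}$ with $B>1$, and $A_0\le C^{-N}B^{-N^2}$, then $A_j\to0$ \cite[Chapter I]{DiB}. Second, if $f$ is compactly supported in $x$, the inequalities of H\"older and Sobolev give
\begin{equation}\label{sob}
\iint|f|^{1+\frac2N}\le\gamma\Big(\sup_t\int f^2dx\Big)^{\frac1N}\iint|Df| .
\end{equation}

\begin{lemma}\label{DG}
There is $\delta_0\in(0,\frac14)$ such that, for every $\delta\in(0,\delta_0]$, there is $\nu(\delta)\in(0,1)$ with the following property. Let $k\le\frac12$, $K=K(k,r)$ and $\Theta=rk^{1-\mu}$. If
\[
|K\cap\{v(\cdot,s)<k\}|\le\nu(\delta)|K|,
\]
then $v\ge k/4$ in $\frac14K$ at all times $t\le0$ with $s+\delta\Theta<t<s+4\delta\Theta$.
\end{lemma}

\begin{proof}
Change variables so that $K$ becomes $K_1$, $s$ becomes $0$ and $\Theta$ becomes $1$. For levels in $[k/4,k]$, inequality \eqref{E} then holds without the powers of the level. We work on a time interval $(0,\tau)$ with $\tau\le4\delta$.

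Let $k/4\le l'<l\le k$, and apply \eqref{sob} to $f=(1-v_l)\zeta^{p_+}$. We have $f^2\le\gamma\Phi(v/l)\zeta^{p_+}$ and $|D_iv_l|\le|D_iv_l|^{p_i}+\chi_{\{v<l\}}$. Hence \eqref{E} gives
\[
\Big(1-\frac{l'}l\Big)^{1+\frac2N}|\{v<l',\,\zeta=1\}|\le\gamma\Big[\int_{\{v(\cdot,0)<l\}}\zeta(x,0)\,dx+\big(1+\|D\zeta\|_\infty^{p_+}+\|\zeta_t\|_\infty\big)|\{v<l,\,\zeta>0\}|\Big]^{1+\frac1N}.
\]

First let $A_j$ be the measure of $\{v<\frac k2(1+2^{-j})\}$ in $\frac12(1+2^{-j})K_1\times(0,\tau)$. With cutoffs independent of time we obtain
\[
A_{j+1}\le\gamma B^j(A_j+\nu)^{1+\frac1N},\qquad A_0\le2^{N+2}\delta,
\]
where $B$ depends on the data. Fix $\delta_0$ so that the sequence defined by the corresponding equalities, with $\nu=0$, tends to zero. Each term of that sequence depends continuously on $\nu$. Therefore, given $\nu_1>0$, we can choose $\nu$ so that $\{v<k/2\}$ has measure at most $\nu_1$ in $\frac12K_1\times(0,\tau)$.

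Next let $A'_j$ be the measure of $\{v<\frac k4(1+2^{-j})\}$ in $\frac14(1+2^{-j})K_1\times(\delta(1-2^{-j}),\tau)$. With cutoffs that vanish at the bottom of these cylinders we obtain $A'_{j+1}\le\gamma\delta^{-2}B^j(A_j')^{1+1/N}$ and $A'_0\le\nu_1$. If $\nu_1$ is small in terms of $\delta$, then $A'_j\to0$.
\end{proof}

We write $\nu_0=\nu(\delta_0)$, and we use the same $\delta_0$ and $\nu(\delta)$ for both sides.

\subsection{Level sets of traces}
Let $I$ be either $\{1,\dots,N\}$ or $I(\bp^0)$. Write $x=(y,z)$ with $y=(x_i)_{i\in I}$, and put
\[
Z_r=\{z:|z_i|^{p_i}<r,\ i\notin I\},\qquad K_1=Y\times Z_1,\qquad\sigma=\sum_{i\notin I}\frac1{p_i}.
\]
If $I=\{1,\dots,N\}$, there is no variable $z$ and $\sigma=0$. The assumption $S(\bp^0)\le1$ gives
\begin{equation}\label{Scond}
\sigma+\frac1{p_j}\le1\qquad\text{for all }j\in I,\ \text{ when }\bp=\bp^0 .
\end{equation}
In particular, $\sigma$ stays away from $1$ when $\bp$ is near $\bp^0$.

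On a box $P$ with edges $\ell_i$, Poincar\'e's inequality reads
\begin{equation}\label{poin}
\fint_P|f-f_P|\le\sum_i\ell_i\Big(\fint_P|D_if|^{p_i}\Big)^{1/p_i},
\end{equation}
where $f_P$ is the mean of $f$. Let $e(f)=\sum_i\fint_{K_1}|D_if|^{p_i}$ be finite. Apply \eqref{poin}, in the variable $z$, on nested translates of $Z_{2^{-l}r}$ inside $Z_r$, and sum over $l$. This gives the anisotropic Morrey inequality: for a.e.\ $y$ the function $f(y,\cdot)$ is continuous, and
\begin{equation}\label{mor}
\osc_{Z_r}f(y,\cdot)\le\gamma\sum_{i\notin I}\Big(r^{1-\sigma}\int_{Z_r}|D_if|^{p_i}dz\Big)^{1/p_i},\qquad 0<r\le1 .
\end{equation}
Thus the trace $f^*(y)=f(y,0)$ is defined for a.e.\ $y$. Moreover, with $\vartheta>0$ depending on the data,
\begin{equation}\label{mor2}
\fint_Y\osc_{Z_r}f(y,\cdot)\,dy\le\gamma\,(1+e(f))\,r^\vartheta .
\end{equation}

\begin{lemma}\label{iso}
Given $\alpha,E>0$, there is $\beta>0$ with the following property. If $0\le f\le1$, $e(f)\le E$, and both $\{f^*=0\}$ and $\{f^*=1\}$ have measure at least $\alpha|Y|$, then $|\{0<f^*<1\}|\ge\beta|Y|$.
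\end{lemma}

\begin{proof}
Otherwise there are exponents $\bp^l\to\bp^0$ and functions $f_l$ satisfying the hypotheses, with $|\{0<f_l^*<1\}|\to0$. Along a subsequence, $f_l\to f$ in $L^1(K_1)$. For every $s\in(1,p_i^0)$ we have $\fint|D_if|^s\le E+1$ by lower semicontinuity. Hence $D_if\in L^{p_i^0}(K_1)$.

By \eqref{mor2}, $f_l^*$ differs in $L^1(Y)$ by at most $\gamma(1+E)r^\vartheta$ from the mean of $f_l(y,\cdot)$ over the cube $\{|z_i|<r\}\subset Z_r$. The same is true for $f$, with $N(E+1)$ in place of $E$. It follows that $f_l^*\to f^*$ in $L^1(Y)$. So $f^*$ takes only the values $0$ and $1$, and it is not constant. We show that this is impossible. From now on $\bp=\bp^0$.

Fix $j\in I$, and freeze the other components of $y$ at values for which $f$ has finite energy in the variables $(x_j,z)$. Almost all values have this property. Let $L\subset(-1,1)$ be an interval of length $r^{1/p_j}$, and let $P=L\times Z_r$. By \eqref{poin}, \eqref{mor} and Jensen's inequality,
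\[
\fint_L|f^*-f_P|\,dx_j\le\gamma\sum_{i\notin I\text{ or }i=j}\Big(r^{1-\sigma-1/p_j}\int_P|D_if|^{p_i}\,dx_j\,dz\Big)^{1/p_i}.
\]
By \eqref{Scond} and the absolute continuity of the integral, the right-hand side tends to zero as $r\to0$, uniformly in $L$.

Suppose that $f^*$ is not constant on this line. Sliding $L$ from a density point of $\{f^*=0\}$ to one of $\{f^*=1\}$, we find for every small $r$ an interval on which $f^*$ has mean $\frac12$. For that interval the left-hand side is at least $\frac12$, a contradiction. Thus $f^*$ is constant on almost every line parallel to a coordinate axis of $Y$, and hence it is constant.
\end{proof}

For a.e.\ time $s$ the function $U^{m_-}(\cdot,s)$ has finite energy. If the side $v$ has the trace property, then $v^*(y,s)=v(y,0,s)$ is defined at such times. Whenever we select a time by averaging, we select one of these.

\begin{lemma}\label{slice}
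Let $v$ have the trace property, and let $\alpha,E,\nu>0$. For every large enough integer $J$, and every $\theta\in(0,4^{-J}]$ that is small enough in terms of $J$, the following holds. If $h\le\frac12$ and
\begin{equation}\label{good}
\sum_{j=0}^{J-1}e(4^{-j}h,s)\le EJ,\qquad|\{v^*(\cdot,s)\ge h\}\cap Y|\ge\alpha|Y|,
\end{equation}
then $|K(\theta h,1)\cap\{v(\cdot,s)<\theta h\}|\le\nu|K(\theta h,1)|$.
\end{lemma}

\begin{proof}
Put $k_j=4^{-j}h$. At least $J/2$ indices $j<J$ satisfy $e(k_j,s)\le2E$, and the sets $\{k_{j+1}<v^*<k_j\}$ are disjoint. So for one such index the corresponding set has measure at most $2|Y|/J$ in $Y$.

Let $f$ be the function $\frac13(4v_{k_j}(\cdot,s)-1)$, rescaled from $K(k_j,1)$ to $K_1$. The rescaling does not change $y$. We have
\[
0\le f\le1,\qquad e(f)\le\gamma E,\qquad|\{f^*=1\}|\ge\alpha|Y|,\qquad|\{0<f^*<1\}|\le2|Y|/J .
\]
Apply Lemma \ref{iso} with $\min\{\alpha,\nu/4\}$ in place of $\alpha$. If $J$ is large, it gives $|\{f^*=0\}|\le\frac\nu4|Y|$, and therefore $\fint_Y(1-f^*)\le\nu/2$.

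The image of $K(\theta h,1)$ under the rescaling is a box $Y\times Z'$ with $0\in Z'\subset Z_r$. Here $r=(4^J\theta)^g$ and $g=\min_{i\notin I}(\mu_i-\mu)>0$. By \eqref{mor2}, $\fint_{Y\times Z'}(1-f)\le\nu$ if $\theta$ is small. For an isotropic side this step is not needed. Since $f=0$ where $v<\theta h$, the lemma follows.
\end{proof}

\section{Propagation of Positivity}

\noindent We first carry positivity forward in time for a side with $\mu\ge1$.

\begin{lemma}\label{pers}
Suppose that $\mu>1$, or that $\mu=1$ and $v$ has the trace property. Given $k\le\frac12$ and $L>0$, there is $\eta>0$ such that, if
\[
|K(k,1)\cap\{v(\cdot,s)<k\}|\le\nu_0|K(k,1)|\qquad\text{for some }s\in[-L,-k^{1-\mu}],
\]
then $v\ge\eta$ in $Q_\eta$.
\end{lemma}

\begin{proof}
Write $\delta=\delta_0$ and $\Theta=k^{1-\mu}$. By Lemma \ref{DG},
\begin{equation}\label{start}
v\ge k/4\quad\text{in }\tfrac14K(k,1)\times(s+\delta\Theta,s+4\delta\Theta).
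\end{equation}

\emph{The case $\mu>1$.} Let $s'=s+2\delta\Theta$, so that $-L\le s'\le-\Theta/2$. Choose $r$, depending on $k$, so that $K_r\subset\frac14K(k,1)$ and $2\delta r(k/4)^{1-\mu}\le\Theta/2$. Define $l$ by $2\delta rl^{1-\mu}=-s'$. Then $(2\delta r/L)^{1/(\mu-1)}\le l\le k/4$. Lemma \ref{DG}, applied in $K(l,r)$ at time $s'$, gives $v\ge l/4$ in $\frac14K(l,r)\times(s'/2,0)$.

\emph{The case $\mu=1$.} Now $\Theta=1$. Suppose that $v\ge h$ in $\frac14K(4h,1)\times(a,a+\delta)$, where $a\le-3\delta$. By \eqref{G2}, there is a time in $(a,a+\delta)$ at which \eqref{good} holds with $E=\gamma_0^2+2^N\gamma_0/\delta$ and $\alpha=4^{-N}$. Lemma \ref{slice} with $\nu=\nu_0$, followed by Lemma \ref{DG}, gives
\[
v\ge\theta h/4\quad\text{in }\tfrac14K(\theta h,1)\times(a+2\delta,a+3\delta).
\]
This is the same statement with $\theta h/4$ and $a+2\delta$ in place of $h$ and $a$. By \eqref{start} we can start with $h=k/4$ and with $a$ a negative odd multiple of $\delta$. After at most $L/\delta$ steps we reach the interval $(-\delta,0)$.
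\end{proof}

The next two lemmas concern isotropic sides with $\mu\le1$.

\begin{lemma}\label{sing}
Let $v$ be isotropic with $\mu\le1$. Given $\alpha,\tau,\varrho>0$, there is $\eta>0$ such that, if $\int_{K_\varrho}v(x,t)\,dx\ge\alpha$ for all $t\in(-\tau,0)$, then $v\ge\eta$ in $Q_\eta$.
\end{lemma}

\begin{proof}
The scaling $x_i\mapsto\varrho^{1/p_i}x_i$, $t\mapsto\varrho t$ preserves \eqref{str}, so we may assume $\varrho=1$. Put $h_0=2^{-N-1}\alpha\le\frac12$. Since $v\le1$,
\[
|K_1\cap\{v(\cdot,t)\ge h_0\}|\ge h_0|K_1|\qquad\text{for }-\tau<t<0 .
\]
Let $\delta=\min\{\delta_0,\tau/4\}$. We shall apply Lemma \ref{slice} with $h_0$ in place of $\alpha$ and with $\nu=\nu(\delta)$. It suffices to find a level $h\le h_0$, bounded away from zero, and a time $s$ such that the first inequality in \eqref{good} holds and
\[
-4\delta(\theta h)^{1-\mu}<s<-2\delta(\theta h)^{1-\mu}.
\]
Indeed, Lemmas \ref{slice} and \ref{DG} then give $v\ge\theta h/4$ in $\frac14K_1\times(-\delta(\theta h)^{1-\mu},0)$.

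If $\mu=1$, take $h=h_0$ and $E=\gamma_0^2+2^N\gamma_0/\delta$, and use \eqref{G2}.

If $\mu<1$, take $E=\gamma_0^2+1$, and let $J,\theta$ be given by Lemma \ref{slice}. Set
\[
h_l=2^{-\frac l{1-\mu}}h_0,\qquad t_l=-4\delta(\theta h_l)^{1-\mu},\qquad\text{so that }\ t_{l+1}=t_l/2 .
\]
Fix $j<J$. The number $\Lambda_j=(4^{-j}h_l)^{\mu-1}(t_{l+1}-t_l)=2\delta(4^j\theta)^{1-\mu}$ does not depend on $l$. Write \eqref{G} at the level $4^{-j}h_l$ on $(t_l,t_{l+1})$, and sum over $l<l_0$. Since $W$ is non-decreasing in the level and $h_{l+1}<h_l$, the terms containing $W$ add up to at least $-2^N$. Hence
\[
\frac1{l_0}\sum_{l<l_0}\fint_{t_l}^{t_{l+1}}e(4^{-j}h_l,t)\,dt\le\gamma_0^2+\frac{2^N\gamma_0}{l_0\Lambda_j}\le E,
\]
provided $l_0\ge2^N\gamma_0/\Lambda_0$. Summing over $j$, we find $l<l_0$ and $s\in(t_l,t_{l+1})$ for which $h=h_l$ has the required properties.
\end{proof}

\begin{lemma}\label{mass}
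Let $v$ be isotropic, with $\mu\le1$ and $(1-\mu)\sum_i1/p_i^0\le1$. Given $\alpha,\tau>0$, there are $\varrho,\alpha'>0$ such that, if $|K_1\cap\{v(\cdot,-\tau)\ge\frac12\}|\ge\alpha$, then $\int_{K_\varrho}v(x,t)\,dx\ge\alpha'$ for all $t\in(-\tau,0)$.
\end{lemma}

\begin{proof}
Fix $\kappa_0\in(0,1)$ with $1-\mu\le\kappa_0\le(\sum_i1/p_i^0)^{-1}$. For a large number $L$, put
\[
\beta=1-\frac1L,\qquad\kappa=\kappa_0+\frac1L,\qquad\varrho=e^L,\qquad q=\frac{p_+}{\kappa_0}.
\]
We may assume that $\kappa/\beta\le\kappa_1:=(1+\kappa_0)/2$. If $\epsilon_*$ is small in terms of $L$, then
\begin{equation}\label{eL}
n_i(p_i-1)\ge1-\kappa,\qquad\sum_i\frac1{p_i}-\frac\beta\kappa\le\frac\gamma L .
\end{equation}
Here and below $\gamma$ does not depend on $L$. Let $d(x)=\max\{1,|x_1|^{p_1},\dots,|x_N|^{p_N}\}$ and $\zeta=(1-L^{-1}\log d)_+$. Then $\zeta=1$ on $K_1$, $\zeta=0$ outside $K_\varrho$, and $|D_i\zeta|^{p_i}\le\gamma L^{-p_i}d^{-1}$. Since $|K_r|=2^Nr^{\sum1/p_i}$, it follows from \eqref{eL} that
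\begin{equation}\label{logvol}
\int_{K_\varrho}d^{-\beta/\kappa}dx\le\gamma L .
\end{equation}

Use \eqref{basic} with $\phi(s)=(s+\varepsilon)^{-1/(nL)}(2^{-n}-s)_+$, for which $|\phi'|\ge\phi/(nL(s+\varepsilon))$. The $i$-th integrand in the last term of \eqref{basic} is at most
\[
\gamma L^{-1}(v^n+\varepsilon)^{(n_i(p_i-1)-1/L)/n}\,d^{-1}\zeta^{q-p_+}.
\]
Let $\varepsilon\to0$. The primitive becomes $H(v)=\int_0^vs^{-1/L}(2^{-n}-s^n)_+ds$, which lies between $v^\beta/\gamma$ and $\gamma v^\beta$ for $0\le v\le1$. By \eqref{eL}, the function $M(t)=\int H(v)\zeta^qdx$ satisfies
\[
M(t_1)-M(t_2)\le\frac\gamma L\int_{t_1}^{t_2}\!\!\int_{K_\varrho}v^{\beta-\kappa}\zeta^{q-p_+}d^{-1}dx\,dt\le\gamma L^{\kappa_1-1}\int_{t_1}^{t_2}M^{1-\kappa/\beta}dt .
\]
In the last step we used H\"older's inequality, \eqref{logvol} and $q-p_+\ge q(1-\kappa/\beta)$.

We have $M(-\tau)\ge M_0:=\min\{1,\alpha/\gamma\}$, and $M$ is continuous. If $M$ reached $M_0/2$, there would be an interval on which it passes from $M_0$ to $M_0/2$ without exceeding $M_0$. This would give $M_0/2\le\gamma\tau L^{\kappa_1-1}$, which is false for large $L$. So $M>M_0/2$ on $(-\tau,0)$, and H\"older's inequality gives the claim.
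\end{proof}

\section{Proving Theorem \ref{T1}}

\subsection{Reducing the oscillation}

\begin{propo}\label{dich}
Let $(\bp^0,\bm^0)$ be compatible. There are $R>1$ and $\eta,\epsilon_*\in(0,1)$, depending only on the data, such that under \eqref{near} every solution $U$ in $Q_R$ with $0\le U\le1$ satisfies
\[
U\ge\eta\ \text{ in }Q_\eta\qquad\text{or}\qquad U\le1-\eta\ \text{ in }Q_\eta .
\]
The same conclusion holds if, instead of compatibility, we assume that $m_i^0=1$ for all $i$, that $S(\bp^0)\le1$, and that $U$ does not depend on time.
\end{propo}

\begin{proof}
We call the two sides $v$ and $w=1-v$, in an order to be specified, and we mark the quantities attached to $w$ with a prime. We must bound one of the sides from below near the origin. Conditions (a)--(e) refer to $(\bp^0,\bm^0)$.

\smallskip\noindent\emph{Case 1: $v$ satisfies the hypotheses of Lemma \ref{mass}.} This covers (a), with $v=1-U$, because $\bar\varkappa\ge0$ means $(2-\bar p)N/\bar p\le1$. It also covers (c) when $\lambda_+\le1$, with $v=U$, because $\varkappa\ge0$ then means $(1-\lambda_+)N/\bar p\le1$.

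Let $K'=K'(\frac12,1)$ and $\tau=2^{\mu'}\delta_0$. If $|K'\cap\{w(\cdot,-\tau)<\frac12\}|\le\nu_0|K'|$, then Lemma \ref{DG} gives $w\ge\frac18$ in $\frac14K'\times(-\tau/2,0)$. Otherwise $|K_1\cap\{v(\cdot,-\tau)\ge\frac12\}|\ge\nu_0|K'|$, and Lemmas \ref{mass} and \ref{sing} bound $v$ from below.

\smallskip\noindent\emph{Case 2: both sides are isotropic and $\mu,\mu'\le1$.} This is (d). Let $\tau>0$ be small. At time $-\tau$ one of the sides, say $v$, is at least $\frac12$ on half of $K_1$. By \eqref{G} with $k=\frac12$, for $-\tau<t<0$ we have
\[
2\int_{2K_1}v(x,t)\,dx\ge\int\big(\Phi(0)-\Phi(2v(x,t))\big)\zeta^{p_+}dx\ge\tfrac12\Phi(0)|K_1|-\gamma\tau .
\]
Fix $\tau$ so that the right-hand side is at least $\frac14\Phi(0)|K_1|$, and apply Lemma \ref{sing}.

\smallskip\noindent\emph{Case 3: both sides satisfy the hypothesis of Lemma \ref{pers}, and either $v$ is isotropic or $I=I'=I(\bp^0)$.} This covers (b), with $v=1-U$, and it covers (e). It also covers (c) when $\lambda_+>1$ and $p_-\ge2$, with $v=U$. If (c) holds and $p_-<2$, then admissibility implies (a). So Cases 1--3 exhaust all compatible pairs.

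Let $K'=K'(\frac12,1)$ and $E=2(\gamma_0^2+2^N\gamma_0)$. Fix $\alpha\in(0,\frac12]$, depending on the data, with $\alpha|K_1|\le\nu_0|K'|$. Choose $J,\theta$ by Lemma \ref{slice}, with $\nu=\nu_0$, for each side that has the trace property. Put $L=\max\{(\theta/2)^{1-\mu},(\theta/2)^{1-\mu'}\}$. By \eqref{G2} there is a time $s\in(-2L,-L)$ at which the first inequality in \eqref{good} holds for both sides, with $h=\frac12$.

If $I=I'$, then $v^*+w^*=1$, so one of the two traces is at least $\frac12$ on half of $Y$. Lemmas \ref{slice} and \ref{pers} bound that side from below.

If $v$ is isotropic and $|K_1\cap\{v(\cdot,s)\ge\frac12\}|\ge\alpha|K_1|$, the same two lemmas bound $v$ from below. If $v$ is isotropic and this inequality fails, then $|K'\cap\{w(\cdot,s)<\frac12\}|\le\nu_0|K'|$, and Lemma \ref{pers} applies to $w$ with $k=\frac12$.

\smallskip\noindent\emph{The stationary case.} Here $I=I'=I(\bp^0)$, and \eqref{G} gives $e(k,t)\le\gamma_0^2$ for both sides. One of the traces is at least $\frac12$ on half of $Y$, and Lemmas \ref{slice} and \ref{DG} bound that side from below.

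\smallskip In each case the lemmas have been used a bounded number of times, in a bounded region, and at levels bounded away from zero. All these bounds depend only on the data. We now fix $R$ and $\epsilon_*$ accordingly.
\end{proof}

\subsection{The iteration}
Translate a point $(x_0,t_0)$ of a compact subset of $\Omega_T$ to the origin, and put
\[
Q(M,r)=\{x:|x_i|^{p_i}<rM^{\lambda_i-1}\ \text{for all }i\}\times(-r,0].
\]
There are $M_0,r_0>0$, uniform on the compact set, such that $u\le M_0$ in $Q(M_0,r_0)$. Whenever $u\le M$ in $Q(M,r)$, the function
\begin{equation}\label{resc}
U(x,t)=\frac1M\,u\Big(\big((rM^{\lambda_i-1}/R)^{1/p_i}x_i\big)_i,\ rt/R\Big)
\end{equation}
is a solution in $Q_R$ with $0\le U\le1$, and \eqref{str} holds for it with the same $C_0,C_1$. By Proposition \ref{dich}, either $u\le(1-\eta)M$ or $u\ge\eta M$ in $Q(M,\eta r/R)$.

Let $M_j=(1-\eta)^jM_0$ and $r_j=(\eta(1-\eta)/R)^jr_0$. Since $\lambda_i>0$, we have $Q(M_{j+1},r_{j+1})\subset Q(M_j,\eta r_j/R)$. Thus either $u\le M_j$ in $Q(M_j,r_j)$ for all $j$, or this holds up to an index $j_0$ for which
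\[
\eta M_{j_0}\le u\le M_{j_0}\qquad\text{in }Q(M_{j_0},\eta r_{j_0}/R).
\]

In the second case, rescale the last cylinder by \eqref{resc}. Since $\eta\le U\le1$, the equation for $U$ satisfies \eqref{str} with all $m_i=1$, and with constants depending only on the data. This structure is preserved when a constant is added to $U$. The pair $(\bp^0,(1,\dots,1))$ is compatible by (d) or (e). Let $R_1,\eta_1$ be the numbers that Proposition \ref{dich} gives for this structure, and decrease $\epsilon_*$ if necessary. We continue the iteration with $R_1,\eta_1$ and with $\lambda_i=p_i-1$, subtracting the infimum before each step. Now \emph{both} alternatives reduce the bound on the oscillation by the factor $1-\eta_1$, so the iteration never stops.

In either case we obtain nested backward cylinders $Q^j$ at $(x_0,t_0)$, with $Q^0=Q(M_0,r_0)$, and numbers $c,\eta_2\in(0,1)$ depending only on the data, with two properties. Each edge of $Q^{j+1}$ is at least $c$ times the corresponding edge of $Q^j$, and
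\[
\osc_{Q^j}u\le(1-\eta_2)^{j-1}M_0 .
\]
Hence the oscillation of $u$ on $\{|x-x_0|<\varrho\}\times(t_0-\varrho,t_0]$ is at most $C\varrho^{\alpha_*}$, where $\alpha_*=\min\{\frac12,\log(1-\eta_2)/\log c\}$ and $C$ is uniform on the compact set. This proves Theorem \ref{T1}. \qed

\section{Proving Theorem \ref{T2}}

\noindent In this section $\lesssim$, $\gtrsim$ and $\simeq$ denote inequalities up to constants depending on $\bp$. The notation of Sections 2--4 is no longer in use. We first construct discontinuous solutions of $u_t=\dv A$ that satisfy, for some positive function $\rho$,
\begin{equation}\label{size}
|D_iu|\lesssim\rho^{-1/p_i},\qquad|A_i|\lesssim\rho^{1/p_i-1},\qquad A\cdot Du\gtrsim\rho^{-1}.
\end{equation}
These inequalities imply $\sum_i|D_iu|^{p_i}\simeq\rho^{-1}$, and hence \eqref{str} with $m_i=1$.

\subsection{Prescribing the level surfaces}
Let $p=p_1=p_-$. We use $y=x_1$ and some of the remaining variables, denoted by $z=(z_i)$, with exponents $p_i$. Throughout, $s\in(-1,1)$ and $d=1-s^2$.

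\begin{lemma}\label{hodo}
Let $h,F,B_i$ be $C^1$ functions of $(s,z,t)$, where $(z,t)$ ranges over an open set, and let $\rho>0$ be continuous. Suppose that $h\to\pm\infty$ as $s\to\pm1$, that
\begin{equation}\label{cons}
h_t+F_s+\dv_zB=0,
\end{equation}
and that
\begin{equation}\label{hsize}
h_s\simeq\rho^{\frac1p},\qquad F\simeq\rho^{\frac1p-1},\qquad|h_{z_i}|\lesssim\rho^{\frac1p-\frac1{p_i}},\qquad|B_i|\lesssim\rho^{\frac1p+\frac1{p_i}-1}.
\end{equation}
Define $u(y,z,t)\in(-1,1)$ by $h(u,z,t)=y$. Evaluating at $s=u$, put
\[
A_{z_i}=B_i/h_s,\qquad A_y=F+\sum_ih_{z_i}A_{z_i}.
\]
Then $u\in C^1$, $u_t=\dv A$, and \eqref{size} holds.
\end{lemma}

\begin{proof}
We have $u_y=1/h_s$, $u_{z_i}=-h_{z_i}/h_s$ and $u_t=-h_t/h_s$. Hence $A\cdot Du=F/h_s$, and \eqref{size} follows from \eqref{hsize}. For a test function $\varphi$, let $\tilde\varphi(s,z,t)=\varphi(h,z,t)$. The change of variable $dy=h_s\,ds$ and \eqref{cons} give
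\[
\int(u_t\varphi+A\cdot D\varphi)\,dy\,dz\,dt=\int(-h_t\tilde\varphi+F\tilde\varphi_s+B\cdot D_z\tilde\varphi)\,ds\,dz\,dt=0 .\qedhere
\]
\end{proof}

\subsection{A stationary example when $S>1$}\label{ex1}
Let $z$ consist of all the variables with $p_i>p$. For $z\ne0$, define
\[
\rho=\sum_i\Big|\frac{z_i}d\Big|^{p_i},\qquad h=s\,d\,\rho^{1/p},\qquad F=\rho^{\frac1p-1},\qquad B_i=-\frac{z_iF_s}{(S-1)\,p_i}.
\]
Since $h=s\big(\sum_id^{p-p_i}|z_i|^{p_i}\big)^{1/p}$, we have $h\to\pm\infty$ as $s\to\pm1$, and
\[
h_s=\rho^{1/p}\Big(d+\frac{2s^2}{p\rho}\sum_i(p_i-p)\Big|\frac{z_i}d\Big|^{p_i}\Big)\simeq\rho^{1/p}.
\]
The bounds on $h_{z_i}$ and $B_i$ in \eqref{hsize} follow from $|z_i|\le d\rho^{1/p_i}$ and $|F_s|\lesssim F/d$. The function $F_s$ is homogeneous of degree $\frac1p-1$ under $z_i\mapsto r^{1/p_i}z_i$. Euler's identity therefore gives
\[
\dv_zB=-\frac1{S-1}\Big(\sum_i\frac1{p_i}+\frac1p-1\Big)F_s=-F_s,
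\]
which is \eqref{cons}. So Lemma \ref{hodo} provides $u$ and $A$, with $\dv A=0$ on $\{z\neq0\}$.

We now cross the axis $z=0$. Let $\rho_0=\sum_i|z_i|^{p_i}\le\rho$. Because $S>1$, the function $\rho_0^{1/p-1}$ is locally integrable in $z$. Since $\int\rho^{-1}dy\simeq\int F\,ds\le2\rho_0^{1/p-1}$, the function $1/\rho$ is locally integrable in $(y,z)$. Moreover, $u$ extends continuously to the points $(y,0)$ with $y\ne0$, where it equals $\operatorname{sign}y$. Thus $u$ is absolutely continuous on almost every coordinate line, and $D_iu\in L^{p_i}_{loc}$.

Let $\chi_r(z)$ be a cutoff that vanishes for $\rho_0<r$, equals $1$ for $\rho_0>2r$, and satisfies $|D_i\chi_r|\lesssim r^{-1/p_i}$. As $\int_{-1}^1|F_s|\,ds=2\rho_0^{1/p-1}$, we have
\[
\int|A_{z_i}D_i\chi_r|\,dy\,dz=\int|B_iD_i\chi_r|\,ds\,dz\lesssim\int_{\{\rho_0<2r\}}\rho_0^{1/p-1}dz\longrightarrow0\qquad\text{as }r\to0 .
\]
Hence $\dv A=0$ in the whole space. Since $u=\operatorname{sign}y$ on the axis and is continuous there for $y\neq0$, its oscillation is $2$ in every neighbourhood of the origin.

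\begin{remark}\label{explicit}\rm
For $\bp=(2,4,4,4)$, put $P=(z_1^4+z_2^4+z_3^4)^{1/2}$. The construction gives
\[
u=\frac{2y}{P+\sqrt{P^2+4y^2}},\qquad A_y=\frac{(1+9u^2)(1-u^2)^2}{(1+u^2)P},\qquad A_{z_i}=\frac{4u(1-u^2)^3z_i}{(1+u^2)P^2},\qquad\rho=\frac{P^2}{(1-u^2)^4}.
\]
\end{remark}

\subsection{A self-similar example when $p_-<2$}\label{ex2}
Suppose that $\bp$ is not admissible and that $S\le1$. Then $p<2$ and $q:=p_+>p$. Since $\frac1p+\frac1q\le S\le1$, we have $q>2$. Let $z$ be a single variable with exponent $q$. Put
\[
a=\frac2p-1\in(0,1),\qquad c=1-\frac2q>0,\qquad b=q-\frac qp,\qquad\kappa=1-a+c .
\]

We need two profiles. Choose $H(\theta)$ smooth, even, positive and non-decreasing for $\theta\ge0$, with
\[
H(\theta)=\theta^{q/p}-\theta^{-b}\qquad\text{for }\theta\ge2 .
\]
Let $\mathcal LH=H/p-\theta H'/q$. Then $\mathcal LH=-\theta^{-b}$ for $\theta\ge2$. We can take $\int_0^2H$ as small as we like, so we may assume that
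\[
\int_0^2\mathcal LH\,d\theta=\Big(\frac1p+\frac1q\Big)\int_0^2H\,d\theta-\frac2qH(2)<0 .
\]
We can then choose $G$ smooth, even and positive, with $G=\theta^{-b}$ for $\theta\ge2$ and $\int_0^2(\mathcal LH+G)=0$. Define
\[
V(\theta)=\int_0^\theta(\mathcal LH+G)-\frac c\kappa\,\theta\,G(\theta).
\]
The integral vanishes for $|\theta|\ge2$. Writing $\langle\theta\rangle=1+|\theta|$, we therefore have
\begin{equation}\label{prof}
H\simeq\langle\theta\rangle^{q/p},\qquad\theta H'\ge0,\qquad|H'|\lesssim\langle\theta\rangle^{q/p-1},\qquad G\simeq\langle\theta\rangle^{-b},\qquad|V|\lesssim\langle\theta\rangle^{1-b}.
\end{equation}

For $\tau=-t>0$, let $\theta=z\,d^{-c}\tau^{-1/q}$ and $\rho=\tau d^{-2}\langle\theta\rangle^q$. Define
\[
h=\tau^{\frac1p}s\,d^{-a}H(\theta),\qquad F=\frac1{2\kappa}\tau^{\frac1p-1}d^{1-a}G(\theta),\qquad B=\tau^{\frac1p+\frac1q-1}s\,d^{c-a}V(\theta).
\]
Using $\theta_s=2cs\theta/d$, we compute
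\begin{align*}
h_s&=\tau^{\frac1p}d^{-a-1}\big[(d+2as^2)H+2cs^2\theta H'\big],& h_z&=\tau^{\frac1p-\frac1q}s\,d^{-a-c}H',\\
h_t&=-\tau^{\frac1p-1}s\,d^{-a}\mathcal LH,& F_s&=\tau^{\frac1p-1}s\,d^{-a}\Big[-G+\frac c\kappa(\theta G)'\Big],
\end{align*}
and $B_z=\tau^{1/p-1}s\,d^{-a}V'$. Thus \eqref{cons} holds. The estimates \eqref{hsize} follow from \eqref{prof} and the identities
\[
a+1=\tfrac2p,\qquad 1-a=2-\tfrac2p,\qquad a+c=\tfrac2p-\tfrac2q,\qquad c-a=2-\tfrac2p-\tfrac2q .
\]
Since $a>0$, we also have $h\to\pm\infty$ as $s\to\pm1$. Lemma \ref{hodo} provides a solution $u$ in $\R^2\times(-\infty,0)$.

We have $\int\rho^{-1}dy\simeq\int F\,ds\lesssim\tau^{1/p-1}$, so $1/\rho$ is integrable on $(-1,1)^2\times(-1,0)$. For $z\ne0$, as $t\uparrow0$, the function $h$ converges to $s\,d^{-a-cq/p}|z|^{q/p}$, which is strictly increasing in $s$. Hence $u(\cdot,t)$ converges a.e., and in $L^2_{loc}$, to a function $u_0$ with $|u_0|\le1$. Finally, $u=s$ along the curve $z=0$, $y=\tau^{1/p}s\,d^{-a}H(0)$, which tends to the origin. So the oscillation of $u$ is $2$ in every backward neighbourhood of the origin.

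\subsection{Making the equation diagonal}

\begin{lemma}\label{diag}
Let $n\ge2$, and let $\mathcal D\subset\R^n\times\R$ be open and bounded. Suppose that $u$, $Du$, $A$ and $\rho>0$ are continuous in $\mathcal D$, that \eqref{size} holds, and that $1/\rho\in L^1(\mathcal D)$. Then there are a continuous function $\phi$ and a vector field $\psi$ on $\R^{n+1}$, both vanishing outside $\mathcal D$, such that
\[
|\phi|\le\tfrac14,\qquad D_i\phi\in L^{p_i},\qquad\psi_i\in L^{\frac{p_i}{p_i-1}},\qquad\phi_t=\dv\psi\ \text{ in }\R^{n+1},
\]
and
\[
A_i+\psi_i=c_i\,|D_i(u+\phi)|^{p_i-2}D_i(u+\phi)\quad\text{a.e.\ in }\mathcal D,\qquad\text{with }c_i\simeq1 .
\]
The same statement holds without the time variable, with $\dv\psi=0$.
\end{lemma}

\begin{proof}
Define the \emph{state} of $(u,A)$ to be $(\xi,b)\in\R^{2n}$, where $\xi_i=\rho^{1/p_i}D_iu$ and $b_i=\rho^{1-1/p_i}A_i$. By \eqref{size}, it takes values in a compact subset $\mathcal K$ of $\{\xi\cdot b>0\}$. Call a segment in $\R^{2n}$ \emph{null} if its direction $(\xi',b')$ satisfies $\xi'\cdot b'=0$. Put
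\[
\mathcal O_L=\{(\xi,b):\ \xi_ib_i>0,\ \ L^{-1}<|\xi_i|,|b_i|<L\ \text{ for all }i\}.
\]
Let $\mathcal U_L$ be the union of all null segments with both endpoints in $\mathcal O_L$. It is bounded, and it is open because such segments can be translated. It suffices to move the state into some $\mathcal O_L$ almost everywhere, since then $c_i=|b_i|/|\xi_i|^{p_i-1}$ lies between $L^{-p_i}$ and $L^{p_i}$.

\smallskip\noindent\emph{Step 1: $\mathcal K\subset\mathcal U_L$ for some $L$.} Let $\xi\cdot b>0$. As $n\ge2$, there are numbers $\pi_i>0$ with $\sum\pi_i=\xi\cdot b$ and $\pi_i\ne2\xi_ib_i$. We choose $(\xi_i',b_i')$ so that
\[
\xi_ib_i+\xi_i'b_i'=\pi_i,\qquad(\xi_i+\xi_i')(b_i+b_i')>0,\qquad(\xi_i-\xi_i')(b_i-b_i')>0 .
\]
There are three cases.
\begin{itemize}
\item If $\xi_ib_i<0$ or $\xi_ib_i\ge\pi_i$, take $(\xi_i',b_i')=r(\xi_i,-b_i)$ with $(1-r^2)\xi_ib_i=\pi_i$.
\item If $0<\xi_ib_i<\pi_i$, take $(\xi_i',b_i')=r(\xi_i,b_i)$ with $(1+r^2)\xi_ib_i=\pi_i$. Here $r^2\ne1$.
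\item If $b_i=0$, take $\xi_i'=|\xi_i|+1$ and $b_i'=\pi_i/\xi_i'$. The case $\xi_i=0$ is symmetric.
\end{itemize}
Then $\xi'\cdot b'=0$, so $(\xi,b)\in\mathcal U_L$ for large $L$. The sets $\mathcal U_L$ are open and increase with $L$, so one of them contains $\mathcal K$. We fix that $L$.

\smallskip\noindent\emph{Step 2: a local modification.} Suppose that the state is continuous near a point $X_0$, with value $(\xi,b)\in\mathcal U_L$ there. Then there are a null direction $(\xi',b')$ and numbers $g_-<0<g_+$ such that $(\xi,b)+g_\pm(\xi',b')\in\mathcal O_L$. Put
\[
\hat\xi_i=\rho(X_0)^{-1/p_i}\xi_i',\qquad\hat b_i=\rho(X_0)^{1/p_i-1}b_i' .
\]
Then $\hat\xi\cdot\hat b=0$. So there is a unit vector $\omega$ with $\hat\xi=|\hat\xi|\,\omega$ and $\hat b\cdot\omega=0$.

Let $g$ be smooth and periodic, with $g_-\le g''\le g_+$, and with $g''\in\{g_-,g_+\}$ on nine tenths of a period. Let $\mathcal B$ be a small ball centred at $X_0$. Let $\chi\in C_c^\infty(\mathcal B)$ satisfy $0\le\chi\le1$, with $\chi=1$ on a concentric ball of measure $\frac9{10}|\mathcal B|$. Define
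\[
f=\varepsilon^2\chi\,g(\omega\cdot x/\varepsilon),\qquad\phi=\hat\xi\cdot Df,\qquad\psi=\hat\xi f_t+\hat b\,\partial_\omega^2f-\omega\,\partial_\omega(\hat b\cdot Df).
\]
Then $\phi_t=\dv\psi$, and
\[
\phi=O(\varepsilon),\qquad D\phi=\chi g''\hat\xi+O(\varepsilon),\qquad\psi=\chi g''\hat b+O(\varepsilon).
\]
If $\mathcal B$ is small, and then $\varepsilon$ is small, the state of $(u+\phi,A+\psi)$ on $\mathcal B$ is uniformly close to $(\xi,b)+\chi g''(\xi',b')$. It therefore lies in $\mathcal U_L$ on all of $\mathcal B$, and in $\mathcal O_L$ on a compact subset of measure at least $\frac12|\mathcal B|$.

\smallskip\noindent\emph{Step 3: exhaustion.} By Vitali's theorem, finitely many disjoint balls as in Step 2 cover half of $\mathcal D$. After the modifications on these balls, the state is continuous with values in $\mathcal U_L$. It lies in $\mathcal O_L$ on a compact set of measure at least $\frac14|\mathcal D|$. Remove this set from $\mathcal D$ and repeat, keeping $|\phi|\le2^{-l-2}$ at the $l$-th stage, $l\ge1$.

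The sum of the functions $\phi$ converges uniformly. Almost every point is removed at some stage, and its state does not change afterwards. Since $\mathcal U_L$ is bounded, the partial sums of $D_i\phi$ and $\psi_i$ are bounded by constant multiples of $\rho^{-1/p_i}$ and $\rho^{1/p_i-1}$. By dominated convergence they converge in $L^{p_i}$ and $L^{p_i/(p_i-1)}$. The limits have all the stated properties. Without the time variable the proof is the same, with $f_t=0$.
\end{proof}

\subsection{The proof concluded}
If $S>1$, apply Lemma \ref{diag} to the example of Section \ref{ex1}, with $\mathcal D$ the cube $\{|y|<1,\ |z_i|<1\}$ minus the axis $z=0$. Otherwise apply it to the example of Section \ref{ex2}, with $\mathcal D=(-1,1)^2\times(-1,0)$. In both cases $\tilde u=u+\phi$ solves
\begin{equation}\label{fin}
\tilde u_t=\sum_iD_i\big(c_i|D_i\tilde u|^{p_i-2}D_i\tilde u\big),\qquad c_i\simeq1 .
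\end{equation}
Moreover $|\tilde u|\le\frac54$, and the oscillation of $\tilde u$ is at least $\frac32$ in every neighbourhood of the origin.

In the second case $\tilde u(\cdot,t)\to u_0$ in $L^2$ as $t\uparrow0$. For $t>0$ we set $c_i=1$, and we continue $\tilde u$ by the solution of \eqref{fin} in $(-1,1)^2$ with initial value $u_0$ and zero lateral values. This solution exists by the theory of monotone operators \cite[Chapter 2]{Lions}. It is continuous in time with values in $L^2$ and has finite energy. Testing with its truncations shows that it is bounded by $1$. The extended function solves \eqref{fin} for $-1<t<1$.

Finally, regard $\tilde u$ as a function of all $N$ space variables, with $c_i=1$ in the unused directions, and let $\hat u=\tilde u+3$. Then $1\le\hat u\le5$. This function solves \eqref{model} with the coefficients $c_i\,(m_i\hat u^{m_i-1})^{1-p_i}$, which lie between two positive constants. Theorem \ref{T2} is proved. \qed

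\begin{proof}[Proof of Corollary \ref{C}]
Necessity in (i) and (ii) is Theorem \ref{T2}. Sufficiency in (i) follows from Theorem \ref{T1}, since an admissible $\bp$ with $m_i=1$ satisfies (d) or (e). For sufficiency in (ii), run the iteration of Section 4.2 with the stationary case of Proposition \ref{dich}. The rescalings preserve independence of time.
\end{proof}

\end{document}
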